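\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[hidelinks]{hyperref}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\esse}{\mathbb{S}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{lemmaletter}[theoremletter]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Delaunay asymptotics for Weingarten ends of cmc type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every properly embedded annular end of a uniformly elliptic Weingarten surface of cmc type in $\R^3$ converges exponentially to a periodic rotational surface of the same class. This extends the theorem of Korevaar, Kusner and Solomon to equations for which no flux formula is available. We first bound the area and the curvature of the end. The decay then follows from the Harnack inequality, after linearizing the equation between the end and its mirror images.
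\end{abstract}
\maketitle

\section{Introduction}

Consider an oriented surface of class $C^2$ in $\R^3$, and let $k_1\geq k_2$ be its principal curvatures. A \textit{Weingarten equation} is a relation:
\begin{equation}\label{eq-W}
k_2=f(k_1),
\end{equation}
where $f:[c,+\infty)\to\R$ is a Lipschitz function with $f(c)=c\geq0$. Throughout the paper the equation is \textit{uniformly elliptic}, that is, for some $\Lambda\in(0,1)$:
\begin{equation}\label{eq-UE}
-\Lambda^{-1}\leq f'\leq-\Lambda\quad\text{almost everywhere},
\end{equation}
and its solutions are called \textit{Weingarten surfaces}. For $c=0$ planes are solutions, and one speaks of equations of minimal type. We are concerned with equations of \textit{cmc type}:
\begin{equation}\label{eq-cmc}
c>0,
\end{equation}
which are solved by the spheres of radius $1/c$ with the inner normal. The choice $f(t)=2c-t$ gives the surfaces of constant mean curvature (cmc).

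The structure theory of properly embedded cmc surfaces rests on two facts. Meeks \cite{meeks} showed that an annular end stays in a solid cylinder, and Korevaar, Kusner and Solomon \cite{kks} showed that it converges exponentially to a Delaunay unduloid. The first fact only needs the maximum principle, and it was extended to Weingarten surfaces by Rosenberg, Sa Earp \cite{rs} and by Aledo, Espinar, G\'alvez \cite{aeg}. The analogues of the unduloids were described by Sa Earp, Toubiana \cite{st} and by Fern\'andez, Mira \cite{fm}. The second fact depends on the flux formula, which comes from the variational nature of the cmc equation. In \cite{kks} the flux bounds the area of the end, prevents its necks from pinching, and selects the limit unduloid. Rosenberg and Sa Earp \cite{rs} obtained the convergence of the ends for the linear relations $aH+bK=1$, with $a,b>0$, which still have a flux. As pointed out in \cite{benedetti-structure}, this part of the theory had not been developed for any other Weingarten equation.

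The corresponding question for equations of minimal type has seen recent progress. Barbieri, G\'alvez, Lian, Zhang \cite{bglz} determined the growth of embedded ends of finite total curvature, with an expansion when $f'(0)=-1$, and Espinar, Mesa \cite{em} deduced a Schoen type theorem. Benedetti \cite[Section 5]{benedetti} found the expansion of unbounded ends when $f'(0)\neq-1$, by an argument in which no flux appears. He shows that the rescaled end is $C^2$-close to a rotational model without umbilical points, and linearizes the equation between two solutions. Their difference is trapped between two monotone quantities $m\leq M$, and the Harnack inequality makes $M-m$ decay geometrically.

In this paper we carry that argument over to the cmc type, and we prove the theorem of Korevaar, Kusner and Solomon for all the equations \eqref{eq-W}-\eqref{eq-UE}-\eqref{eq-cmc}. By an \textit{annular end} we mean a properly embedded Weingarten surface homeomorphic to $\esse^1\times[0,+\infty)$. We show (Theorem \ref{thm-main}) that, outside a compact set and in suitable cylindrical coordinates, every annular end is a radial graph:
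\[
u(\theta,z)=r(z)+O(e^{-\beta z})\quad\text{in }C^2,\qquad\beta>0,
\]
where $r$ is the periodic profile of a rotational solution. Nothing is assumed on the area or on the curvature of the end. The mean curvature may change sign, and the equation need not be differentiable at umbilical points.

Section \ref{sec-local} collects the local theory and the rotational examples. In Section \ref{sec-area} we prove that the area of an end grows linearly. The point is that many parallel sheets in a surface of genus zero would force the end to enclose many disjoint solid caps. In Section \ref{sec-curvature} we bound the curvature. A blow-up shows that an end with pinching necks has no umbilical points far out. The Codazzi equation then provides two closed $1$-forms, whose periods take the place of the flux.

Section \ref{sec-reflection} adapts the reflection argument of \cite{kks}, and shows that the translates of the end accumulate only at rotational solutions. In Section \ref{sec-expansion} we apply the scheme of \cite{benedetti}. The two solutions are now the end and its mirror image, and $m$, $M$ are the two critical positions of a moving plane.

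\section{Interior estimates and rotational examples}\label{sec-local}

We write $x=(x_1,x_2,z)$ for the points of $\R^3$. The unit normal, the shape operator, the mean curvature and the Gaussian curvature of a surface are $N$, $A$, $H$, $K$, and $D_r(p)$ is the intrinsic disc of radius $r$. For the moment we allow $c=0$.

Put $f(t)=2c-t$ for $t<c$. For a symmetric matrix $A$ with eigenvalues $k_1\geq k_2$, define $\Phi(A)=k_2-f(k_1)$. Then \eqref{eq-W} is equivalent to $\Phi(A)=0$, and the monotonicity of eigenvalues gives:
\begin{equation}\label{eq-Phi}
\Lambda\operatorname{tr}B\leq\Phi(A+B)-\Phi(A)\leq\Lambda^{-1}\operatorname{tr}B\quad\text{for }B\geq0.
\end{equation}
The shape operator of a graph with the upper normal is represented by the matrix $A[u]=G\,D^2u\,G$, where $G=(1+|Du|^2)^{-1/4}(\mathrm{Id}+Du\otimes Du)^{-1/2}$. Hence the difference $w$ of two solutions solves a linear equation with measurable coefficients:
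\begin{equation}\label{eq-linear}
a^{ij}w_{ij}+b^iw_i=0.
\end{equation}
Its ellipticity constants and the bound for $b$ depend only on $\Lambda$ and on bounds for the first two derivatives of the solutions (compare \cite[Section 2]{bglz}). In particular, the interior and boundary maximum principles hold. We also need a classical consequence of the similarity principle.

\begin{lemmaletter}[\cite{bn}]\label{lem-BN}
Let $g\in C^0\cap W^{1,2}_{\mathrm{loc}}$ be a complex function on a planar domain, with $|g_{\bar\zeta}|\leq\kappa|g_\zeta|+C|g|$ almost everywhere for some $\kappa<1$. Then either $g\equiv0$, or the zeros of $g$ are isolated and have positive winding number.
\end{lemmaletter}

The next facts are essentially known, see \cite{hopf,gmt,bglz}. We include the proof because $f$ is only Lipschitz.

\begin{lemma}\label{lem-local}
Weingarten surfaces have the following properties.
\begin{itemize}
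\item[(i)] Assume that $D_r(p)$ is relatively compact, does not reach the boundary, and that $|A|\leq1/r$ on it. Then a neighborhood of $p$ is the graph of a function $u$ over the disc of radius $r/4$ in the tangent plane, with $|D^2u|\leq C/r$ and $[D^2u]_{C^\alpha}\leq Cr^{-1-\alpha}$. Here $C$ and $\alpha\in(0,1)$ depend only on $\Lambda$.
\item[(ii)] Two solutions over a connected domain which agree on an open set coincide.
\item[(iii)] The shape operator is in $W^{1,2}_{\mathrm{loc}}$. On a connected surface which is not totally umbilical, the umbilical points are isolated, and the principal line fields have negative index there.
\end{itemize}
\end{lemma}
\begin{proof}
Dilations preserve \eqref{eq-UE}, so in (i) we can take $r=1$. The curvature bound gives a graph with bounded $C^2$ norm over the disc of radius $1/2$. The difference quotients $w$ of $u$ are bounded in $C^1$ and solve \eqref{eq-linear}. By \cite[Theorem 12.4]{gt} they are locally bounded in $C^{1,\alpha}$, which proves (i). For (ii), apply Lemma \ref{lem-BN} to the $\zeta$-derivative of the difference of the two solutions.

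By \eqref{eq-linear}, the difference quotients also satisfy $|D^2w|^2\leq-C\det D^2w+C$. Integration by parts against a cutoff bounds them in $W^{2,2}_{\mathrm{loc}}$, so $A\in W^{1,2}_{\mathrm{loc}}$. Write the metric as $2\lambda|d\zeta|^2$ in an isothermal coordinate, and let $Q\,d\zeta^2$ be the Hopf differential. Then $|Q|/\lambda=(k_1-k_2)/2$, and the Codazzi equation reads $Q_{\bar\zeta}=\lambda H_\zeta$. By \eqref{eq-UE}, $H$ is a Lipschitz function of $|Q|/\lambda$, with constant $\kappa_0=\frac{1-\Lambda}{1+\Lambda}<1$. Therefore:
\[
|Q_{\bar\zeta}|\leq\tfrac{\kappa_0}{2}\left(|Q_\zeta|+|Q_{\bar\zeta}|\right)+C|Q|,
\]
and Lemma \ref{lem-BN} applies to $Q$. The index of an umbilical point is $-1/2$ times the winding number of $Q$.
\end{proof}

We say that the surfaces $\Sigma_n$ \textit{converge} to an immersion $X:S\to\R^3$ if every compact subdomain of $S$ has, for large $n$, orientation preserving embeddings into $\Sigma_n$ which tend to $X$ in $C^2$. The convergence is \textit{full} in an open set $U$ if $X:S\to U$ is proper and, given a compact subset of $U$, the embeddings of some fixed subdomain eventually cover its intersection with $\Sigma_n$. By Lemma \ref{lem-local} and Ascoli-Arzel\`a, Weingarten surfaces through the origin, with the same $\Lambda$ and with uniformly bounded curvature on intrinsic discs of diverging radii about it, subconverge to a complete connected surface. If both the curvature and the area are locally uniformly bounded in $\R^3$, and the surfaces are proper with diverging boundaries, we get a full limit, possibly disconnected.

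From now on $c>0$, and after a dilation \textit{we assume $c=1$}. Then $k_1\geq1\geq k_2$. Let $k_*>1$ be the zero of $f$. From $1-\Lambda^{-1}(k_1-1)\leq k_2\leq1-\Lambda(k_1-1)$ we get, for some positive constants $C_1$, $C_2$:
\begin{equation}\label{eq-AK}
1\leq|A|^2\leq C_1-C_2K,\qquad K\leq k_*.
\end{equation}
For $k>1$ and $k<1$ respectively, define:
\[
P_1(k)=\exp\int_{k_*}^k\frac{dt}{t-f(t)},\qquad P_2(k)=\exp\int_k^0\frac{dt}{f^{-1}(t)-t}.
\]
Both denominators are at least $(1+\Lambda)|t-1|$. Thus, at non umbilical points:
\begin{equation}\label{eq-P}
P_i(k_i)\leq C|A|^{\frac1{1+\Lambda}},\qquad i=1,2.
\end{equation}

Consider now the rotational surface with profile $r(z)$ and normal pointing towards the axis. Its principal curvatures along parallels and meridians are:
\[
k=\frac{1}{r\sqrt{1+r'^2}},\qquad \hat k=-\frac{r''}{(1+r'^2)^{3/2}}.
\]
In the region $\mathcal O=\{k>1\}$ of the $(r,r')$-plane, the Weingarten equation becomes:
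\begin{equation}\label{eq-ODE}
\hat k=f(k).
\end{equation}
Define $I=rP_1(k)$ on $\mathcal O$. Since $k'=r'(\hat k-k)/r$, along any profile we have:
\begin{equation}\label{eq-I}
\frac{dI}{dz}=r'P_1(k)\,\frac{\hat k-f(k)}{k-f(k)},
\end{equation}
so $I$ is a first integral of \eqref{eq-ODE}. In the coordinates $(k,r')\in(1,+\infty)\times\R$:
\[
I=\frac{j(k)}{\sqrt{1+r'^2}},\qquad j(k)=\frac{P_1(k)}{k},\qquad(\log j)'=\frac{f(k)}{k(k-f(k))},
\]
and $j$ tends to $0$ at $1$ and at $+\infty$. Hence $I:\mathcal O\to(0,1/k_*]$ is proper, and its only critical point is the maximum $(k_*,0)$, which corresponds to the cylinder. Since $|f(k)|\geq\Lambda|k-k_*|$, near this point $1/k_*-I$ is at least a positive multiple of the squared distance from it. The other level sets are regular closed curves without equilibria. So all the solutions of \eqref{eq-ODE} in $\mathcal O$ are periodic. We call the corresponding surfaces \textit{unduloids}, the cylinder included (see \cite{st,fm} for smooth $f$).

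\section{The area estimate}\label{sec-area}

The class of Weingarten surfaces is invariant under isometries and under passing to subdomains, contains the unit sphere, and satisfies the interior and boundary maximum principles. These are the hypotheses of the following result.

\begin{theoremletter}[\cite{aeg}, Section 5]\label{thm-AEG}
There is a constant $h_0$ such that every compact, connected, embedded Weingarten surface with nonempty boundary in a plane lies within distance $h_0$ of that plane. Moreover, every annular end is contained in a solid half-cylinder.
\end{theoremletter}

We fix an annular end $E$ for the rest of the paper, and we allow constants to depend on $f$ and $E$. We can assume that $E$ lies in a vertical solid cylinder, with $z\to+\infty$ at infinity. The part of $E$ in an open horizontal half-space above $\partial E$ has exactly one unbounded component. This component separates the half-space, and we call $W$ the side into which $N$ points. After a vertical translation, $0$ is a regular value of $z$ on $E$, and the plane $\{z=0\}$ lies in the half-space, above all the bounded components. Set:
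\[
\Sigma=E\cap\{z\geq0\},\qquad\Sigma(t,r)=\Sigma\cap\{|z-t|\leq r\}.
\]
Thus, in $\{z>0\}$, the surface $\Sigma$ is the boundary of $W$ and $N$ is its inner normal.

We start by counting the caps cut off by a plane.

\begin{lemma}\label{lem-caps}
Let $v$ be a unit vector with $v_3\neq0$, let $\ell$ be an affine function with gradient $v$, and let $h\in(0,1)$. Then at most $C(h|v_3|)^{-3}$ components of $\Sigma\cap\{\ell>h\}$ contain a point where $\ell\geq3h$.
\end{lemma}
\begin{proof}
At most one component is unbounded. A component containing a point of $\partial\Sigma$ where $\ell\geq2h$ contains either a whole curve of $\partial\Sigma$ or an arc of $\partial\Sigma$ of length $h$, so there are at most $C/h$ of these. Fix a regular value $h'\in(2h,5h/2)$ of $\ell$. Each of the remaining components to be counted contains a compact component $S$ of $\Sigma\cap\{\ell\geq h'\}$, disjoint from $\partial\Sigma$, with $\max_S\ell=h'+d$ and $d\geq h/2$. By Theorem \ref{thm-AEG}, $d\leq h_0$. Let $V_S\subset\{z>0\}$ be the bounded component of $\{\ell>h'\}\setminus S$.

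We claim that $V_S$ does not meet $\Sigma$. Since $k_1>0$, we have $N=-v$ at every interior local maximum of $\ell$ on $\Sigma$. So $N$ points into $V_S$ along $S$. Assume that $\Sigma\cap V_S\neq\emptyset$, and let $y$ maximize $\ell$ on this set. Then $N(y)=-v$, so the ray from $y$ in the direction $v$ starts outside $W$. But its next point on $\Sigma$ belongs to $S$, which is reached from inside $W$. This contradiction proves the claim. In particular, the sets $V_S$ are pairwise disjoint.

We now bound their volume from below. The diameter $b$ of $S$ satisfies $d\leq b\leq C/|v_3|$. Let $G$ be the set of the points of $S$ which maximize $v'\cdot x$ on $S$, for some unit vector $v'$ with $|v'-v|\leq d/(4b)$. At such a point $\ell\geq h'+3d/4$, $N=-v'$ and $0\leq K\leq k_*$. The area formula for $N$ gives $\Area(G)\geq(d/b)^2/C$. Alexandrov reflection of $S$ in the level planes of $\ell$ can be continued down to the level $h'+d/2$. So the open segments of length $d/2$ issuing from the points of $G$ in the direction $-v$ lie in $V_S$, and they are disjoint. Since $|N\cdot v|\geq1/2$ on $G$:
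\[
\operatorname{Vol}(V_S)\geq\frac{d^3}{Cb^2}\geq\frac{h^3v_3^2}{C}.
\]
All the $V_S$ lie in the part of the cylinder where $h'<\ell<h'+h_0$, whose volume is $C/|v_3|$. The lemma follows.
\end{proof}

For $\sigma\in(0,1)$, a point $p\in\Sigma\cap\{z\geq1\}$ is called \textit{$\sigma$-regular} if $|A|\leq1/\sigma$ on $D_\sigma(p)$. In the next three statements $t\geq5$, and the constants do not depend on $t$.

\begin{lemma}\label{lem-regular}
There are $q,\sigma_0>0$ such that, for $\sigma\leq\sigma_0$, the set of the $\sigma$-regular points of $\Sigma(t,2)$ has area at most $C\sigma^{-q}$.
\end{lemma}
\begin{proof}
Choose a maximal family of $\sigma$-regular points of $\Sigma(t,2)$ at mutual intrinsic distance at least $\sigma/4$. By Lemma \ref{lem-local}(i), it is enough to bound their number by a power of $1/\sigma$. Put:
\[
\rho=\sigma^{2+2/\alpha},\qquad\delta=\rho^3.
\]
The pairs $(p,N(p))$ range in a subset of $\R^3\times\esse^2$ which is covered by $C\delta^{-5}$ sets of diameter $\delta$. So we only need to bound the number of points $p_1,p_2,\dots$ of the family which correspond to one of these sets.

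Let $G_i\subset\Sigma$ be the graph of the function $u_i$ of Lemma \ref{lem-local}(i) over the disc $\{|y|\leq\rho\}$ of $T_{p_i}\Sigma$. The $G_i$ are pairwise disjoint. By the choice of $\rho$, on this disc:
\begin{equation}\label{eq-taylor}
|Du_i|\leq C\sigma^3,\qquad D^2u_i=A(p_i)+o(1),
\end{equation}
where $o(1)$ tends to zero with $\sigma$, uniformly.

\medskip\noindent
\fbox{\textbf{Points with $H\geq1/4$}}\,: We show that there is at most one. As for the one-sided neighborhoods of cmc surfaces \cite{mt}, the reason is that $W$ is thick at such a point $p_i$. We claim that $p_i+sN(p_i)\notin\Sigma$ for $0<s\leq10\delta$. Otherwise, let $\psi_s=u_i+s(1-|y|^2/\rho^2)$. Since $\Sigma$ is embedded, there is a first $s\in(0,10\delta]$ for which the graph of $\psi_s$ over $\{|y|<\rho\}$ touches $\Sigma$. The region between the graphs of $u_i$ and $\psi_s$ lies in $W$. So at the contact point $N$ points downwards, and $A\leq-A[\psi_s]$. By \eqref{eq-taylor}, $A[\psi_s]=A(p_i)+o(1)$. Let $k_1$, $k_2$ be the principal curvatures at $p_i$. Using \eqref{eq-Phi} and $-k_2<k_1$, we find:
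\[
0\leq\Phi(-A[\psi_s])=-k_1-f(-k_2)+o(1)\leq-k_1-f(k_1)+o(1)\leq-\tfrac12+o(1),
\]
which is false for small $\sigma$. This proves the claim.

Now, the $G_i$ contain disjoint graphs of small slope over the disc of radius $\rho/2$ in $T_{p_1}\Sigma$. These graphs are ordered. If $G_j$ is above $G_i$, then $G_j$ meets the segment of the claim, because $|p_i-p_j|\leq\delta$. So only the highest graph can have $H(p_i)\geq1/4$.

\medskip\noindent
\fbox{\textbf{Points with $H<1/4$}}\,: Let $p_1,\dots,p_n$ be these points. There $k_1\geq1$ and $k_2\leq-1/2$. Choose a unit vector $v$ with $|v-N(p_1)|\leq\delta$ and $|v_3|\geq\delta/2$, and set:
\[
\ell(x)=v\cdot(x-p_1),\qquad h=\rho^2/20.
\]
On $G_i$ we have $|\ell-u_i|\leq2\delta<h$. Let $\gamma_i^+$, $\gamma_i^-$ be the arcs of $G_i$ over the diameters in the principal directions of $k_1$, $k_2$. By \eqref{eq-taylor}, $\pm u_i\geq|y|^2/5$ on $\gamma_i^\pm$. So $\pm\ell>-h$ along $\gamma_i^\pm$, and $\pm\ell\geq3h$ at its endpoints.

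We form two abstract graphs $\mathcal G^\pm$. The edges of $\mathcal G^\pm$ are the $n$ arcs $\gamma_i^\pm$, and its vertices are the components of $\Sigma\cap\{\pm\ell>h\}$ containing their endpoints. Let $n^\pm$ be the number of vertices. The space $Z^\pm\subset\mathbb F_2^n$ of the cycles modulo $2$ of $\mathcal G^\pm$ has dimension at least $n-n^\pm$. An element of $Z^\pm$ gives a cycle in $E$, by joining the endpoints of its arcs inside $\Sigma\cap\{\pm\ell>h\}$. The cycles given by $a\in Z^+$ and $b\in Z^-$ meet only at the points $p_i$ with $a_i=b_i=1$, where they cross transversally. Since $E$ has genus zero, $\sum a_ib_i=0$ modulo $2$. Thus $Z^+$ and $Z^-$ are orthogonal, and $\dim Z^++\dim Z^-\leq n$. By Lemma \ref{lem-caps}:
\[
n\leq n^++n^-\leq C(h\delta)^{-3},
\]
which is the required bound.
\end{proof}

\begin{lemma}\label{lem-singular}
For $r\leq2$ and $\sigma\leq1/4$, the set of the points of $\Sigma(t,r)$ which are not $\sigma$-regular has area at most $C\sigma^2\int_{\Sigma(t,r+4\sigma)}|A|^2$.
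\end{lemma}
\begin{proof}
Let $p$ be such a point. As in \cite{cs}, let $x_0$ maximize $|A(x)|(2\sigma-d(p,x))$ on $D_{2\sigma}(p)$. The maximum is larger than $1$. So, for $r_0=1/(2|A(x_0)|)$, we have $D_{r_0}(x_0)\subset D_{2\sigma}(p)$ and $|A|\leq1/r_0$ on $D_{r_0}(x_0)$. By Lemma \ref{lem-local}(i), $|A|\geq1/(4r_0)$ on a disc of radius $r_0/C$. Hence $\int_{D_{2\sigma}(p)}|A|^2\geq1/C$.

Let $F$ be a maximal set of such points at mutual distance at least $4\sigma$, and let $T$ be the integral in the statement. By the above, $F$ has at most $CT$ elements, and it remains to estimate the area of its $4\sigma$-neighborhood. Use geodesic polar coordinates around the points of $F$, and stop each geodesic at length $4\sigma$, or earlier if it ceases to minimize the distance from $F$. Along a geodesic the Jacobian solves $J''=-KJ$, so $J(s)\leq s(1+\int|K|J)$. Integrating, the area is at most $8\sigma^2(2\pi\#F+T)$. This computation is valid for smooth surfaces, and the inequality extends to $C^2$ surfaces by approximation.
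\end{proof}

The two lemmas combine through a local Gauss-Bonnet estimate, in the spirit of Ilmanen \cite{ilmanen}.

\begin{proposition}\label{prop-area}
We have $\Area(\Sigma(t,1))\leq\int_{\Sigma(t,1)}|A|^2\leq C$.
\end{proposition}
\begin{proof}
Let $a(r)$ be the area of $\Sigma(t,r)$, and let $T(r)=\int_{\Sigma(t,r)}|A|^2$. For almost every $s$, the surface $\Sigma(t,s)$ is bounded by $m$ regular closed planar curves, for some $m$. It has genus zero, so its Euler characteristic is at least $-m$. Let $\kappa$ be the curvature of the boundary in $\R^3$. Each curve has total curvature at least $2\pi$, and $|\kappa||\nabla z|\leq|A|$. So the Gauss-Bonnet formula gives:
\[
-\int_{\Sigma(t,s)}K\leq2\pi m+\int_{\partial\Sigma(t,s)}|\kappa|\leq2\int_{\partial\Sigma(t,s)}\frac{|A|}{|\nabla z|}.
\]
Let $1\leq r<r+2\eta\leq2$, and average over $s\in(r,r+\eta)$. By \eqref{eq-AK}, the coarea formula and Young's inequality:
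\[
T(r)\leq Ca(r+\eta)+\frac C\eta\int_{\Sigma(t,r+\eta)}|A|\leq\frac14T(r+\eta)+\frac C{\eta^2}\,a(r+\eta).
\]
For $\sigma\leq\min\{\sigma_0,\eta/4\}$, Lemmas \ref{lem-regular} and \ref{lem-singular} give $a(r+\eta)\leq C\sigma^{-q}+C\sigma^2T(r+2\eta)$. Taking for $\sigma$ a small fixed multiple of $\eta$, we get:
\[
T(r)\leq\tfrac12T(r+2\eta)+C\eta^{-2-q}.
\]
Iterate this from $r=1$, with $2\eta_j=(1-\xi)\xi^j$ and $\xi^{2+q}=3/4$. Since $T(2)$ is finite, we obtain $T(1)\leq C\sum_j(2/3)^j$.
\end{proof}

\section{On the curvature of an annular end}\label{sec-curvature}

Let $\gamma$ be an oriented regular closed $C^1$ curve without umbilical points. We denote by $2\pi\tau(\gamma)$ the total change along $\gamma$ of the oriented angle from $\gamma'$ to the principal line of $k_1$. For a compact domain $\Omega\subset E$ bounded by such curves, the Poincar\'e-Hopf formula says that the sum of the indices of the umbilical points is $\chi(\Omega)+\tau(\partial\Omega)$. By Lemma \ref{lem-local}(iii):
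\begin{equation}\label{eq-PH}
\chi(\Omega)+\tau(\partial\Omega)\leq0,
\end{equation}
with equality if and only if $\Omega$ has no umbilical points. A simple closed curve in $E$ is \textit{essential} if it separates $\partial E$ from infinity.

To study blow-up limits we use the following result, as in \cite[Lemma 2.1]{bglz}.

\begin{theoremletter}[\cite{huber,white}]\label{thm-white}
Let $S$ be a complete, connected, oriented surface immersed in $\R^3$, with $K\leq0$ and $\int_S|A|^2<+\infty$. Then $S$ is conformally a compact surface $\bar S$ minus finitely many points, the immersion is proper, and $N$ extends continuously to $\bar S$.
\end{theoremletter}

\begin{lemma}\label{lem-necks}
Assume that $|A|$ is unbounded on $E$. Then there are $\lambda_n\to+\infty$ and a diverging sequence of essential curves $\gamma_n$, without umbilical points, such that:
\[
\tau(\gamma_n)=0,\qquad\operatorname{length}(\gamma_n)\leq C/\lambda_n,\qquad|A|\leq2\lambda_n\text{ on }\gamma_n.
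\]
\end{lemma}
\begin{proof}
Choosing points as in Lemma \ref{lem-singular}, we find a diverging sequence $p_n$ and radii $r_n\leq1$ such that, with $\lambda_n=|A(p_n)|$, we have $\lambda_nr_n\to+\infty$ and $|A|\leq2\lambda_n$ on $D_{r_n}(p_n)$. A subsequence of $\lambda_n(\Sigma-p_n)$ converges to a complete, connected, non flat immersed surface $S$. It solves \eqref{eq-W}-\eqref{eq-UE} for a limit of the functions $f(\lambda_nt)/\lambda_n$, which has $c=0$. So $K\leq0$ on $S$, the zeros of $K$ are the umbilical points, and $N$ is an orientation reversing quasiregular map.

By Proposition \ref{prop-area}, Theorem \ref{thm-white} applies to $S$. By Sto\"ilow's theorem, $N:\bar S\to\esse^2$ is a branched covering. The compact subdomains of $S$ embed in $E$, so $\bar S$ is a sphere. Let $e$ be the number of ends of $S$, and let $d_1,\dots,d_e\geq1$ be the multiplicities of $N$ at the punctures.

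Each end of $S$ projects, along its limit normal, as a finite covering of the exterior of a disc. This covering has one sheet, because the approximating surfaces are embedded, and a closed curve in $\esse^1\times\R$ which covers $\esse^1$ more than once is not embedded. The limit normals are parallel, since otherwise two ends would meet transversally. A generic height function on $S$ has $2|\deg N|$ critical points, all saddles, and its gradient has index $2$ at each puncture. So $|\deg N|=e-1$. As $N$ takes at most two values at the punctures:
\begin{equation}\label{eq-degree}
d_1+\dots+d_e\leq2(e-1).
\end{equation}

Write the $i$-th end as the graph of a function $u$, with the upper normal and with $Du\to0$ at infinity. Near infinity, $Du$ is a $d_i$-fold covering of a punctured neighborhood of $0$. For a small generic $\epsilon$, the set $\Gamma_i=\{|Du|=\epsilon\}$ is then a Jordan curve around the puncture without umbilical points. Along it $\det D^2u<0$, so it is of class $C^1$. Orient $\Gamma_i$ counterclockwise. Since $Du$ reverses the orientation and sends the exterior of $\Gamma_i$ inside the circle of radius $\epsilon$, the vector $D^2u\,\Gamma_i'$ makes $d_i$ counterclockwise turns.

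Let $\phi$ be the angle of the positive eigenline of $D^2u$, and let $\psi$ be the angle of $\Gamma_i'$. Deforming the eigenvalues to $\pm1$, we deform $D^2u\,\Gamma_i'$ to a vector of angle $2\phi-\psi$. So the eigenline makes $(d_i+1)/2$ turns. The same holds for the projection of the principal line of $k_1$, which also lies in the cone where $D^2u$ is positive. Therefore:
\begin{equation}\label{eq-tau}
\tau(\Gamma_i)=\frac{d_i-1}2.
\end{equation}

The curves $\Gamma_i$ form the oriented boundary of a compact domain of $S$. For large $n$, consider the copy of this domain in $E$, whose boundary curves still satisfy \eqref{eq-tau}. Its complement has $e$ components. Let $m\in\{1,2\}$ be the number of those which contain $\partial E$ or are unbounded. The others are discs, and for them \eqref{eq-PH} reads $1-(d_i-1)/2\leq0$, that is, $d_i\geq3$. By \eqref{eq-degree}:
\[
3(e-m)+m\leq2(e-1),
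\]
so $m\leq e\leq2m-2$. Hence $e=m=2$ and $d_1=d_2=1$. The copy $\gamma_n$ of $\Gamma_1$ is then essential, and it has the required properties.
\end{proof}

\begin{theorem}\label{thm-curvature}
The second fundamental form of $E$ is bounded.
\end{theorem}
\begin{proof}
Assume it is not, and take the curves $\gamma_n$ of Lemma \ref{lem-necks}. We can suppose that they are disjoint, and that each one separates the previous one from infinity. On the annulus between $\gamma_1$ and $\gamma_n$, equality holds in \eqref{eq-PH}. So the part $E'$ of $E$ beyond $\gamma_1$ has no umbilical points. Applying \eqref{eq-PH} again, we get:
\begin{equation}\label{eq-tauzero}
\tau(\gamma)=0\quad\text{for every essential $C^1$ curve }\gamma\subset E'.
\end{equation}
In particular there is a global orthonormal principal frame $X_1,X_2$ on $E'$. Let $\omega_1,\omega_2$ be the dual forms. By Lemma \ref{lem-local}(iii), these objects and $k_1,k_2$ belong to $C^0\cap W^{1,2}_{\mathrm{loc}}$. Take the exterior derivative of $dN+k_2\,dx=(k_2-k_1)\omega_1X_1$, and then its component along $X_1$. Doing the same with the indices exchanged, we find the Codazzi equations:
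\[
dk_1\wedge\omega_1+(k_1-k_2)\,d\omega_1=0,\qquad dk_2\wedge\omega_2+(k_2-k_1)\,d\omega_2=0.
\]
By the definition of $P_1$ and $P_2$, they say that the continuous forms:
\[
\eta_i=P_i(k_i)\,\omega_i,\qquad i=1,2,
\]
are weakly closed. Their local primitives are the classical curvature line parameters of a Weingarten surface, which are closely related to Bryant's quadratic differential \cite{bryant}. By \eqref{eq-P}:
\begin{equation}\label{eq-period}
\int_{\gamma_n}|\eta_i|\leq C\lambda_n^{\frac1{1+\Lambda}-1}\longrightarrow0.
\end{equation}
The periods of $\eta_i$ do not depend on $n$, so they vanish. Hence there is a $C^1$ local diffeomorphism $\Psi:E'\to\R^2$ with $d\Psi=(\eta_1,\eta_2)$.

By \eqref{eq-period}, $\Psi(\gamma_n)$ lies in a closed disc $B_n$ whose radius tends to zero. Let $\Omega$ be the compact annulus between $\gamma_n$ and $\gamma_m$. Since $\Psi$ is open, the boundary of $\Psi(\Omega)$ lies in $B_n\cup B_m$. The complement of $B_n\cup B_m$ is connected and unbounded, so $\Psi(\Omega)\subset B_n\cup B_m$. The two discs meet, because $\Omega$ is connected. It follows that $\Psi$ has a limit $y_0$ at infinity.

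The set $\Psi^{-1}(y_0)$ is discrete, so some essential curve $\gamma\subset E'$ avoids it. Let $0<\epsilon<\operatorname{dist}(y_0,\Psi(\gamma))$. Beyond $\gamma$, the set $\{|\Psi-y_0|=\epsilon\}$ is a compact $1$-manifold which separates $\gamma$ from infinity. So it has an essential component $\tilde\gamma$, which $\Psi$ maps as a covering onto a circle. The vector $(\eta_1(\tilde\gamma'),\eta_2(\tilde\gamma'))$ has then nonzero winding number, and so does $(\omega_1(\tilde\gamma'),\omega_2(\tilde\gamma'))$. The latter winding number is $\pm\tau(\tilde\gamma)$, against \eqref{eq-tauzero}.
\end{proof}

\section{Alexandrov reflection at infinity}\label{sec-reflection}

This section follows the ideas of \cite{kks}, in particular the Alexandrov function and the use of tilted planes. We give the details because, as $H$ may change sign, limit surfaces may touch themselves from either side.

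\begin{definition}
Let $X:S\to\R^3$ be an immersion and $\nu$ a unit vector. Two points $p,q\in S$ form a \textit{$\nu$-pair} if either $p\neq q$ and $X(p)-X(q)\in\R\nu$, or $p=q$ and $N(p)\cdot\nu=0$. The \textit{center} of the pair is $\frac12(X(p)+X(q))\cdot\nu$.
\end{definition}

A limit of pairs is a pair, also when $\nu$ varies and when the surfaces converge fully. Observe next that a piece of Weingarten surface ruled by segments parallel to $\nu$ lies in a round cylinder of radius $1/k_*$. If $\nu$ is not vertical, this cylinder has bounded intersection with any vertical solid cylinder. So, by Lemma \ref{lem-local}(ii), $E$ contains no such piece. The same holds for a full limit of diverging vertical translates of $E$, which has no compact components because $E$ contains no closed surface.

\begin{lemma}\label{lem-contact}
Let $U$ be a convex open set, and let $T_n$ be rigid motions such that each compact subset of $U$ eventually lies in $T_n(\{z>0\})$. Assume that $T_n\Sigma$ converges fully in $U$ to $X:S\to U$, and that no open piece of $S$ is ruled by segments parallel to $\nu$. Assume also that the $\nu$-pairs of $T_n\Sigma$ in each compact subset of $U$ have center at most $t+o(1)$.

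Then every $\nu$-pair $(p,q)$ of $S$ has center at most $t$. If the center is $t$, the reflection in $\{x\cdot\nu=t\}$ maps some sheet of $S$ through $X(p)$ to some sheet through $X(q)$, preserving the normals.
\end{lemma}
\begin{proof}
Use $s=x\cdot\nu$ as a coordinate. Let $(p,q)$ have center at least $t$, with $s(p)\geq s(q)$. Then $s_0=s(p)\geq t$.

\medskip\noindent
\fbox{\textbf{Case 1: $N(p)\cdot\nu=0$}}\,: The sheet through $p$ is the graph of a function $u(s,y)$ over its tangent plane, and it is a limit of graphs $u_n$ in $T_n\Sigma$. Consider the quotient:
\[
\frac{u_n(a,y)-u_n(b,y)}{a-b},
\]
extended by $\partial_su_n$ for $a=b$. Its zeros give pairs with center $(a+b)/2$. So it has constant sign where $a+b>2t+o(1)$, and the same quotient for $u$ does not change sign where $a+b\geq2t$. Thus $w=u(s,y)-u(2s_0-s,y)$ does not change sign for $s>s_0$. It solves \eqref{eq-linear} and vanishes with its gradient at $p$. By the boundary maximum principle, $w\equiv0$. If $s_0>t$, then $\partial_su$ is odd about $s_0$ and does not change sign near $p$. So it vanishes, and the sheet is ruled, which is excluded. Hence $s_0=t$, $X(q)=X(p)$, and the sheet is symmetric.

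\medskip\noindent
\fbox{\textbf{Case 2: $N(p)\cdot\nu\neq0$}}\,: Now $q\neq p$, and the sheet through $p$ is a graph $s=g(y)$, with $y$ near some $y_0\in\nu^\perp$. Passing to the limit in the hypothesis, any other point of $S$ over such a $y$ has $s\leq2t-g(y)$. So the center is $t$, and $p$ is the only point of $S$ over $y_0$ which can have $s>s(q)$. Moreover, the other sheets through $X(q)$ touch the graph of $2t-g$ from one side, so they are graphs too.

Therefore, near the segment joining $X(q)$ to $X(p)$, the surface $T_n\Sigma$ consists of finitely many graphs $g_n^1>g_n^2>\cdots$, at least two. Along a subsequence, the first two converge to sheets $g^1$, $g^2$ with $g^2\leq2t-g^1$, with equality at $y_0$. The region between $g_n^1$ and $g_n^2$ lies either in $T_nW$ or in its complement, so $N\cdot\nu$ has opposite signs on these two graphs. Hence $g^2$ and $2t-g^1$ solve the same equation, and they coincide by the maximum principle.
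\end{proof}

For a horizontal $\nu$ and $z>0$, let $\mu_\nu(z)$ be the largest center of a $\nu$-pair of $\Sigma$ at height $z$. Such pairs exist, since $N\cdot\nu=0$ at a point of the section which maximizes $x\cdot(e_3\times\nu)$.

\begin{lemma}\label{lem-monotone}
The function $\mu_\nu$ is non-increasing.
\end{lemma}
\begin{proof}
Fix $z_0>0$, let $U=\{z>z_0\}$, and put $\nu_\epsilon=\cos\epsilon\,\nu-\sin\epsilon\,e_3$ for small $\epsilon>0$. On $\Sigma$ we have $x\cdot\nu_\epsilon\to-\infty$ at infinity. So the centers of the $\nu_\epsilon$-pairs of $\Sigma$ contained in $\overline U$ have a maximum $t_\epsilon$, and the points of the maximizing pairs form a compact set $Z$. If $Z\subset U$, Lemma \ref{lem-contact} for the constant sequence shows that $Z$ is open in $E$, which is impossible. So some maximizing pair has a point at height $z_0$. Letting $\epsilon\to0$, we get $\limsup t_\epsilon\leq\mu_\nu(z_0)$.

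Now apply Lemma \ref{lem-contact} with $t=\mu_\nu(z_0)$, taking as $T_n$ the rotation of angle $1/n$ which fixes the origin and sends $\nu_{1/n}$ to $\nu$. It follows that all the $\nu$-pairs of $\Sigma$ in $U$ have center at most $\mu_\nu(z_0)$.
\end{proof}

\begin{proposition}\label{prop-limits}
For every sequence $z_n\to+\infty$, a subsequence of $E-z_ne_3$ converges fully to a single vertical unduloid, with multiplicity one. Its axis does not depend on the sequence.
\end{proposition}
\begin{proof}
By Proposition \ref{prop-area} and Theorem \ref{thm-curvature}, a subsequence has a full limit $X:S\to\R^3$. For a horizontal $\nu$, let $t_\nu=\lim_{z\to+\infty}\mu_\nu(z)$, and let $R_\nu$ be the reflection in $\{x\cdot\nu=t_\nu\}$. Lemma \ref{lem-contact} applies with $t=t_\nu$, and the pairs realizing $\mu_\nu(z_n)$ subconverge to a pair of $S$ with center $t_\nu$. By Lemma \ref{lem-local}(ii), there are components $S'$, $S''$ of $S$ with $R_\nu X(S')=X(S'')$.

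There are countably many components, so the same $S'$, $S''$ occur for infinitely many $\nu$. Composing two of these reflections, we see that $X(S')$ is invariant under rotations about vertical axes, by infinitely many angles. They all fix the axis of the smallest vertical cylinder containing $X(S')$. Since $X(S')$ is closed, $S'$ is rotational, and so is $S''$.

Fix one of these $\nu$. Exchanging $S'$ and $S''$ if necessary, the axis of $S'$ lies in $\{x\cdot\nu\geq t_\nu\}$. Then $N$ is not vertical along any parallel of positive radius, since a point of such a parallel would be a pair with center larger than $t_\nu$. So the tangent to a maximal profile curve off the axis is never horizontal. This curve has no umbilical points, by Lemma \ref{lem-local}(iii). If $k_1$ were the curvature of the meridians, then $k_1\geq1$ would force the profile to have length at most $\pi$. Both its ends would reach the axis, and $S'$ would be compact. So $k_1$ is the curvature along the parallels, the profile solves \eqref{eq-ODE} in $\mathcal O$, and $X(S')$ is an unduloid. It is covered once by $S'$, because $E$ is embedded.

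We show that there are no other components. Fix a generic $L>h_0$. For large $n$, $E-z_ne_3$ contains a tube close to the part $|z|\leq L$ of the unduloid, with boundary in $\{z=\pm L\}$. Its complement has two components $E^\pm$, attached at $z=\pm L$. If $E^+$ were bounded, the part above $z=-L$ of its union with the tube would violate Theorem \ref{thm-AEG}. So $E^+$ is unbounded and $E^-$ is bounded. The same argument, upside down, shows that $E^-$ contains the boundary of the end. Theorem \ref{thm-AEG}, applied to $E^+\cap\{z\leq L\}$ and to $E^-\cap\{z\geq-L\}$, now shows that $E^\pm$ do not meet $\{|z|<L-h_0\}$. As $L$ is arbitrarily large, $S=S'$.

Finally, the axis lies in $\{x\cdot\nu=t_\nu\}$ for every $\nu$, and this determines it.
\end{proof}

\section{The asymptotic expansion}\label{sec-expansion}

Take the axis given by Proposition \ref{prop-limits} as the $z$-axis. For large $z$, the end is then a radial graph:
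\[
(\theta,z)\mapsto\left(u(\theta,z)\cos\theta,\,u(\theta,z)\sin\theta,\,z\right).
\]
The function $u$ is bounded away from zero, and $u_\theta,u_{\theta\theta}\to0$ as $z\to+\infty$. By Lemma \ref{lem-local}(i), it is uniformly bounded in $C^{2,\alpha}$. At this stage the neck size and the phase of the nearby unduloid could still drift. We exclude this with the Harnack argument of \cite[Section 5]{benedetti}.

\begin{lemma}\label{lem-decay}
There is $\beta>0$ such that $\max_\theta u(\theta,z)-\min_\theta u(\theta,z)\leq Ce^{-\beta z}$.
\end{lemma}
\begin{proof}
Fix a horizontal $\nu$. The constants below do not depend on it, and we rotate the coordinates so that $\nu=e_1$. Let:
\[
M(z)=\mu_\nu(z),\qquad m(z)=-\mu_{-\nu}(z)
\]
be the largest and the smallest center of a $\nu$-pair at height $z$. By Lemma \ref{lem-monotone}, $M$ is non-increasing and $m$ is non-decreasing. Both tend to $0$.

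For $|t|\leq t_0$, with $t_0$ small, and for large $z$, let $u^t$ be the radial function of the end with respect to the vertical line through $(t,0,0)$. Define:
\[
w^t(\theta,z)=u^t(\pi-\theta,z)-u^t(\theta,z),\qquad|\theta|\leq\pi/2.
\]
The two terms describe the end and its mirror image in $\{x_1=t\}$. They solve the same equation in cylindrical coordinates, with uniform $C^2$ bounds. So, as for \eqref{eq-linear}, $w^t$ solves:
\begin{equation}\label{eq-linear2}
a^{ij}w_{ij}+b^iw_i+b^0w=0,\qquad w(\pm\pi/2,z)=0,
\end{equation}
with uniform ellipticity constants and uniformly bounded coefficients.

Implicit differentiation gives $\partial_tu^t=-\cos\theta-(u^t_\theta/u^t)\sin\theta$. The last term is $C^1$-small as a function of $\theta$, if $t_0$ is small and $z$ is large. Since $\partial_tw^t$ vanishes at $\theta=\pm\pi/2$, we get:
\begin{equation}\label{eq-dt}
\cos\theta\leq\partial_tw^t\leq3\cos\theta.
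\end{equation}
The function $v^t=w^t/\cos\theta$ extends continuously to $|\theta|\leq\pi/2$, and its zeros correspond exactly to the $\nu$-pairs with center $t$. By \eqref{eq-dt} it increases with $t$, with slope between $1$ and $3$. Moreover $v^0\to0$ uniformly as $z\to+\infty$. So, for large $z$ and each $\theta$, it vanishes at exactly one value $t=t(\theta,z)$, and:
\[
M(z)=\max_\theta t(\theta,z),\qquad m(z)=\min_\theta t(\theta,z).
\]

Fix a large $z_0$, and write $M=M(z_0)$, $m=m(z_0)$. By monotonicity, $w^M\geq0\geq w^m$ for all $z\geq z_0$. By \eqref{eq-dt}, $w^M-w^m\geq M-m$ at the point $(0,z_0+1)$. So one of the nonnegative solutions $w^M$, $-w^m$ is at least $(M-m)/2$ there. Assume it is $w^M$, the other case being symmetric. Apply to \eqref{eq-linear2} the Harnack inequality \cite[Corollary 9.25]{gt} in the interior of the rectangle $|\theta|<\pi/2$, $z_0<z<z_0+2$, and the barrier of Hopf's lemma at the two points $(\pm\pi/2,z_0+1)$. We find a uniform $\epsilon\in(0,1)$ such that:
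\[
w^M(\theta,z_0+1)\geq3\epsilon(M-m)\cos\theta.
\]
Then \eqref{eq-dt} gives $t(\theta,z_0+1)\leq M-\epsilon(M-m)$ for all $\theta$. In both cases:
\[
M(z_0+1)-m(z_0+1)\leq(1-\epsilon)\left(M(z_0)-m(z_0)\right).
\]
By iteration, $M(z)-m(z)\leq Ce^{-\beta z}$. Since $m(z)\leq0\leq M(z)$, \eqref{eq-dt} gives $|w^0|\leq3Ce^{-\beta z}$. Any two values of $\theta$ are exchanged by the reflection associated with some $\nu$, and the lemma follows.
\end{proof}

As in the study of isolated singularities by Caffarelli, Gidas and Spruck \cite{cgs}, the asymptotic symmetry reduces the problem to a perturbed ordinary differential equation.

\begin{theorem}\label{thm-main}
Let $E\subset\R^3$ be a properly embedded surface of class $C^2$, homeomorphic to $\esse^1\times[0,+\infty)$, which solves \eqref{eq-W}-\eqref{eq-UE}-\eqref{eq-cmc}. Then, after a rigid motion and outside a compact set, $E$ is the radial graph of a function $u(\theta,z)$, $z\geq z_1$. Moreover, there are an unduloid for the same equation, with profile $r$, and constants $C,\beta>0$ such that:
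\[
|u-r|+|D(u-r)|+|D^2(u-r)|\leq Ce^{-\beta z}.
\]
\end{theorem}
\begin{proof}
The first statement was proved above. Let $\bar u(z)=u(0,z)$. In what follows $\beta>0$ may decrease from line to line. By Lemma \ref{lem-decay} and interpolation with the $C^{2,\alpha}$ bound, $u-\bar u=O(e^{-\beta z})$ in $C^2$.

By Proposition \ref{prop-limits}, the curve $Y=(\bar u,\bar u')$ eventually stays in a compact subset of $\mathcal O$, and the rotational surface with profile $\bar u$ eventually has $k>\hat k$. Its principal curvatures differ from those of $E$ by $O(e^{-\beta z})$, so:
\begin{equation}\label{eq-perturbed}
\hat k=f(k)+O(e^{-\beta z}).
\end{equation}
That is, $Y'=V(Y)+O(e^{-\beta z})$, where $V$ is the locally Lipschitz vector field of \eqref{eq-ODE}. By \eqref{eq-I}, $I(Y)$ converges exponentially to some $I_\infty\in(0,1/k_*]$. Let $\Gamma=\{I=I_\infty\}$. The description of $I$ in Section \ref{sec-local} gives:
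\[
\operatorname{dist}(Y(z),\Gamma)=O(e^{-\beta z}).
\]

If $\Gamma$ is a point, $Y$ converges exponentially to the constant solution. Otherwise $\Gamma$ is a closed orbit, of period $T$. Let $Y_n$ be the solution whose value at $nT$ is a point of $\Gamma$ nearest to $Y(nT)$. By Gronwall's inequality:
\[
|Y-Y_n|\leq Ce^{-\beta nT}\quad\text{on }[nT,(n+1)T].
\]
Hence $|Y_{n+1}-Y_n|\leq Ce^{-\beta nT}$ at $(n+1)T$. By Gronwall's inequality and periodicity, such a bound holds on all of $\R$. So $Y_n$ converges uniformly, at a geometric rate, to a solution $(r,r')$.

In both cases $Y=(r,r')+O(e^{-\beta z})$ for the profile $r$ of an unduloid. Finally, \eqref{eq-perturbed} gives $\bar u''=r''+O(e^{-\beta z})$.
\end{proof}

\begin{corollary}
Let $S\subset\R^3$ be a connected, properly embedded surface without boundary which solves \eqref{eq-W}-\eqref{eq-UE}-\eqref{eq-cmc}, with finite genus $g$ and a finite number $e\geq1$ of ends. Then each end converges exponentially to an unduloid. In particular, $S$ has bounded curvature, linear area growth, and at most $4g+2e-4$ umbilical points.
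\end{corollary}
\begin{proof}
The ends are annular, so only the last statement needs a proof. Far out the ends have no umbilical points, and their cross sections have $\tau=0$. So the indices of the umbilical points add up to $\chi(S)=2-2g-e$, and each of them is at most $-1/2$.
\end{proof}

\begin{remark}
Assume only that $f$ is of class $C^1$ on an interval $[c,b)$, with $f(c)=c>0$ and $f'<0$. Theorem \ref{thm-main} still holds for the ends with $\sup k_1<b$, since $f$ can be modified beyond $\sup k_1$ so as to satisfy \eqref{eq-UE}. We make no claim when both this bound and \eqref{eq-UE} are dropped. In particular, the linear relations of \cite{rs} are not uniformly elliptic, so that result is complementary to ours.
\end{remark}

\end{document}
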